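\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{prpstn}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmrk}[thrm]{Remark}
\newtheorem{step}{Step}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\SL}{\mathrm{SL}(d)}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Ob}{\overline{\Omega}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}
\DeclareMathOperator{\cof}{cof}

\begin{document}
\title[Controllability of incompressible hyperelastic solids]{Global exact boundary controllability of incompressible hyperelastic solids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a bounded incompressible elastic body in dimension $d\geq 2$ which undergoes finite deformations and is controlled through its surface. The stored energy may be any strongly elliptic function of superlinear growth. We prove that two smooth states of arbitrary size, isotopic to the reference configuration, are joined by a classical solution in every time above an explicit threshold. This threshold depends only on the body and the material, and it vanishes for strain-stiffening materials. First, approximate controllability in small time is obtained by moving the body with fast potential flows and holding it in a succession of plane shears. The remaining error is then removed by a local exact controllability theorem for the quasilinear system.
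\end{abstract}
\maketitle

\section*{Introduction}
Boundary controls can steer a perfect incompressible fluid between arbitrary smooth states, as Coron \cite{Coron} and Glass \cite{Glass} showed by the return method. Their proofs sweep the fluid out of the domain and replace it. This is impossible for a solid, which consists of the same particles at all times. Moreover, the shear waves of a solid obey quasilinear hyperbolic equations, whose smooth solutions can break down \cite{John}. The exact controllability results known to us for elastic bodies in several dimensions concern linear models or states close to equilibria. We show here that, for incompressible solids, no restriction on the size of the states is needed.

Let $\Omega\subseteq\R^d$, $d\geq2$, be a bounded domain with smooth boundary. A motion of the body is a family of embeddings $X(t,\cdot)\colon\Ob\to\R^d$ which, together with a pressure $p$, satisfies
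\begin{equation}\label{eq:main}
\begin{cases}
\partial_t^2X=\Dv\big(DW(\nabla X)-p\cof\nabla X\big), & \text{in }(0,T)\times\Omega,\\
\det\nabla X=1, & \text{in }(0,T)\times\Omega,\\
(X,\partial_tX)(0,\cdot)=(X_0,V_0), & \text{in }\Omega.
\end{cases}
\end{equation}
The stored energy $W$ is a smooth function on $\SL$. We fix a smooth extension to a neighborhood of $\SL$, the choice of which only affects $p$. The control is the position of the surface of the body, or the traction applied to it; see Remark~\ref{rem:controls}. There is no body force. The aim is to achieve
\begin{equation}\label{eq:target}
(X,\partial_tX)(T,\cdot)=(X_1,V_1)\quad\text{in }\Omega .
\end{equation}
Two assumptions are made on the material:
\begin{enumerate}
\item[(H1)] \emph{Strong ellipticity:} $D^2W(F)[\eta\otimes\xi,\eta\otimes\xi]>0$ for all $F\in\SL$ and all nonzero $\eta,\xi\in\R^d$ with $\xi\cdot F^{-1}\eta=0$.
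\item[(H2)] \emph{Superlinear growth:} $W(F)/|F|\to+\infty$ as $|F|\to\infty$ in $\SL$.
\end{enumerate}
The lines $F+\R\,\eta\otimes\xi$ in (H1) are exactly the rank-one lines contained in $\SL$. Thus (H1) does not depend on the extension of $W$.

The main obstacle is visible in the following consequence of \eqref{eq:main}:
\begin{equation}\label{eq:kelvin}
\partial_t\big((\nabla X)^{\top}\partial_tX\big)=(\nabla X)^{\top}\Dv DW(\nabla X)+\nabla\big(\tfrac12|\partial_tX|^2-p\big).
\end{equation}
Through the pressure, the boundary acts instantly on the whole body, but it only contributes a gradient to \eqref{eq:kelvin}. The circulation along a closed material curve can be changed by the elastic force alone. We shall use the pressure to place the body in configurations whose elastic force changes the circulation in the desired way.

\section{Main results and plan of the work}
We write $(\nabla v)_{ik}=\partial_kv_i$ and $(\dv\Theta)_i=\partial_k\Theta_{ik}$, with summation over repeated indices. The symbol $\Dv$ is the divergence in the material variable $y$. A field $v$ is called curl-free if $\nabla v$ is symmetric, and $B_\rho$ is the open ball of radius $\rho$ centered at the origin.

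A pair $(X_0,V_0)$ is an \emph{admissible state} if
\[
X_0=\Phi_0|_{\Ob},\qquad V_0=u_0\circ X_0,
\]
where $u_0\in C_c^\infty(\R^d;\R^d)$ is divergence-free and $\Phi_0$ is the time-one map of a smooth, compactly supported, time-dependent, divergence-free field on $\R^d$.

For $A\in\SL$, the slowest shear wave speed $c(A)>0$ at the homogeneous deformation $A$ is given by
\[
c(A)^2:=\min\big\{D^2W(A)[\eta\otimes\xi,\eta\otimes\xi]\ :\ |\eta|=|\xi|=1,\ \xi\cdot A^{-1}\eta=0\big\}.
\]
With $R$ the radius of the smallest closed ball containing $\Omega$, we set
\[
T_*:=\inf_{A\in\SL}\frac{2R}{c(A)}\in[0,\infty).
\]

\begin{thrm}\label{thm:exact}
Assume {\rm(H1)} and {\rm(H2)}, and let $T>T_*$ and $m\geq3$. For all admissible states $(X_0,V_0)$ and $(X_1,V_1)$, there is a solution
\[
(X,p)\in C^2([0,T];C^m(\Ob;\R^d))\times C([0,T];C^m(\Ob))
\]
of \eqref{eq:main} and \eqref{eq:target} such that $X(t,\cdot)$ is an embedding for every $t$.
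\end{thrm}

If the target only has to be approached, every positive time suffices.

\begin{thrm}\label{thm:approx}
Assume {\rm(H1)} and {\rm(H2)}, and let $T>0$, $m\geq0$ and $\delta>0$. For all admissible states $(X_0,V_0)$ and $(X_1,V_1)$, there is a solution $(X,p)$ of \eqref{eq:main}, smooth on $[0,T]\times\Ob$, such that $X(t,\cdot)$ is an embedding for every $t$ and
\[
\|X(T,\cdot)-X_1\|_{C^m(\Ob)}+\|\partial_tX(T,\cdot)-V_1\|_{C^m(\Ob)}<\delta .
\]
\end{thrm}

\begin{rmrk}
The assumptions cover the usual models of rubber and soft tissue.
\begin{itemize}
\item For the neo-Hookean energy $\frac{\mu}{2}|F|^2$, one has $T_*=2R/\sqrt\mu$. If $\Omega$ is a ball, this is the time a shear wave needs to cross a diameter.
\item For the Mooney--Rivlin energy $\frac{\mu_1}{2}|F|^2+\frac{\mu_2}{2}|\cof F|^2$, with $d=3$, $\mu_1>0$ and $\mu_2\geq0$, one has $T_*\leq2R/\sqrt{\mu_1+\mu_2}$.
\item For $W(F)=h(|F|^2)$ with $h'>0$ and $h''\geq0$, one has $c(A)^2\geq2h'(|A|^2)$. If $h'$ is unbounded, as in Fung's model or in Yeoh's model with positive coefficients, then $T_*=0$. Such solids are globally exactly controllable in arbitrarily small time.
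\end{itemize}
\end{rmrk}

\begin{rmrk}\label{rem:controls}
As in \cite{Coron,Glass}, the system is left underdetermined, and the controls are read off from the solution. One may take the boundary position $X|_{\partial\Omega}$, or the traction $(DW(\nabla X)-p\cof\nabla X)\nu$, where $\nu$ is the outer normal of $\Omega$.

The boundary position determines the motion. Indeed, two motions with the same initial state and boundary position occupy the same region at each time. Their Eulerian velocities and their inverse maps agree on the boundary of that region. Hence the energy argument for Lemma~\ref{lem:cauchy}\,(a) applies without boundary terms.
\end{rmrk}

\begin{rmrk}
If $\partial\Omega$ is connected, smooth divergence-free fields on a deformed copy of $\Ob$ have compactly supported divergence-free extensions. Admissibility then means that $V_0\circ X_0^{-1}$ is smooth and divergence-free, and that $X_0$ is smoothly isotopic to the inclusion through volume-preserving embeddings. Such an isotopy is necessary for reaching the reference configuration.

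If $\Omega$ is convex and contains $0$, the maps $\lambda^{-1}(X_0(\lambda y)-X_0(0))+\lambda X_0(0)$, $0<\lambda\leq1$, deform $X_0$ into a linear map. Since $\SL$ is connected, every smooth state compatible with incompressibility is then admissible.
\end{rmrk}

\begin{rmrk}
The controls act on the whole surface, and no bound on their size is given. In Theorem~\ref{thm:exact} the solution may depend on $m$. We do not prove that $T_*$ is optimal when it is positive.
\end{rmrk}

\subsection{Related literature and outline of the proofs}
For linear elasticity, exact boundary controllability goes back to Lions \cite{Lions}; anisotropic bodies are treated by Alabau and Komornik \cite{AK}. The linearization of \eqref{eq:main} for an isotropic material at rest is a wave equation with a pressure term. Its control and stabilization were studied by Lions \cite{LionsP}, by Cavalcanti et al.\ \cite{Cav}, by Chaves-Silva \cite{CS}, and by Chaves-Silva and Sun \cite{CSS}. For the Cauchy and Dirichlet problems of the nonlinear system, see Ebin and Saxton \cite{ES} and Hrusa and Renardy \cite{HR}.

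For quasilinear hyperbolic equations, local exact controllability is due to Li and Rao \cite{LR} in one dimension. Scalar wave equations in several dimensions are treated by Zhou and Lei \cite{ZL}, by Yao \cite{Yao} and by Zhang \cite{Zhang}; the last reference also surveys the open problems. Yao moreover joins distant equilibria by a chain of local steps, in a time which is not quantified. These results do not cover large states away from equilibrium. Large states can be controlled in ideal magnetohydrodynamics, see Kukavica et al.\ \cite{KNV} and Kukavica and O\.za\'nski \cite{KO}, but there the fluid is again exchanged through the boundary. We know of no earlier controllability result for \eqref{eq:main}, even for small data.

Our proofs deal with three difficulties.
\begin{itemize}
\item Fast motions driven by the boundary are potential flows. Glass and Horsin \cite{GH} used such flows to move a surface of particles, while we must position every particle. We show that conjugates of potential flows by linear strains span a dense space of divergence-free fields. The reduction to plane shears is reminiscent of Anders\'en's theorem \cite{And}. The passage to an enlarged control system by fast switching follows Agrachev and Sarychev \cite{AS}; see also Nersesyan \cite{Ner}.
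\item The circulation has to be changed before the solution can break down. In the enlarged system the body can be held in any configuration. Holding it in a strong plane shear changes one Fourier mode of the circulation at a prescribed rate.
\item The local problem is quasilinear and has a nonlinear constraint. In terms of the velocity and the projected elastic force, the constraints are linear and no derivative is lost. We control the resulting system by the Hilbert uniqueness method \cite{Lions}, using multipliers \cite{Kom} and a compactness-uniqueness argument as in \cite{BLR}.
\end{itemize}

Section~\ref{sec:prep} introduces the enlarged system on a torus and its Cauchy theory. In Section~\ref{sec:main}, both theorems are deduced from two propositions. These are proved in Sections~\ref{sec:approx} and~\ref{sec:local}.

\section{Preparations and notation}\label{sec:prep}
The body is placed in a large torus $\T=(\R/L\mathbb{Z})^d$, identified with the cube $(-L/2,L/2)^d$. We use the following notation:
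\begin{itemize}
\item $\|\cdot\|_k$ is the norm of $H^k(\T)$, $\|\cdot\|=\|\cdot\|_0$, and $s>d/2+3$ is a fixed integer.
\item $H^k_\sigma$ and $C^\infty_\sigma$ consist of the divergence-free fields with zero mean. The orthogonal projection onto $H^0_\sigma$ is $P$. Its kernel consists of the curl-free fields, constants included.
\item For $k\geq s-1$, $\cS^k$ is the set of pairs $z=(u,a)$ such that $u\in H^k_\sigma$, $a-x\in H^{k+1}(\T)$ has zero mean, and $\det\nabla a=1$. We put $|z|_k:=\|u\|_k+\|\nabla a-I\|_k$ and $\cS^\infty:=\bigcap_k\cS^k$.
\end{itemize}
For $z\in\cS^k$, the map $a$ is a diffeomorphism of $\T$ and of $\R^d$. It assigns to a point $x$ the label of the particle located there. We write
\[
X:=a^{-1},\qquad G:=\nabla a,\qquad F:=G^{-1},\qquad \tau:=DW(F)F^{\top}.
\]

The enlarged system has three controls: a number $\theta(t)\geq0$, a drift $w(t)\in C^\infty_\sigma$, and a force $f(t)$. It reads
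\begin{equation}\label{eq:ext}
\begin{cases}
\partial_ta+U\cdot\nabla a=0,\qquad U:=\theta u+w,\\
\partial_tu+P\big[U\cdot\nabla u+(\nabla w)^{\top}u\big]=P\big[\theta\dv\tau+f\big].
\end{cases}
\end{equation}
The first equation preserves the mean of $a-x$ and the condition $\det\nabla a=1$. In particular, an admissible state defines an element $z_0=(u_0,\Phi_0^{-1})$ of $\cS^\infty$ on every sufficiently large torus.

Three special cases of \eqref{eq:ext} will be used.

\smallskip
\emph{Elastodynamics.} For $\theta=1$ and $w=0$, one obtains the Eulerian equations
\begin{equation}\label{eq:euler}
\partial_ta+u\cdot\nabla a=0,\qquad \partial_tu+P[u\cdot\nabla u]=P[\dv\tau+f].
\end{equation}

\emph{Drifting.} Let $\theta=0$ and $f=0$, and let $\Xi$ be the flow of $w$ over some time interval. Over this interval the state changes by
\begin{equation}\label{eq:drift}
X\mapsto\Xi\circ X,\qquad u\mapsto P\,\Xi_\sharp u,\qquad\text{where }\ \Xi_\sharp u:=\big((\nabla\Xi)^{-\top}u\big)\circ\Xi^{-1}.
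\end{equation}
Since $\Xi_\sharp$ preserves curl-free fields, \eqref{eq:drift} is a group action.

\smallskip
\emph{Holding.} Let $\theta=1$, $f=0$ and $w=-u$. Then $U=0$, and $(\nabla w)^\top u=-\frac12\nabla|u|^2$ is annihilated by $P$. Hence
\begin{equation}\label{eq:hold}
X(t)=X(0),\qquad u(t)=u(0)+t\,P\dv\tau(0).
\end{equation}

The next lemma rests on the classical energy method for incompressible elasticity, cf.\ \cite{ES}.

\begin{lmm}\label{lem:cauchy}
Let $S>0$.
\begin{enumerate}
\item[(a)] For a given initial state and controls in $L^\infty(0,S;\R\times H^{s+1}_\sigma\times H^s)$, the system \eqref{eq:ext} has at most one solution in $L^\infty(0,S;\cS^s)$.
\item[(b)] Let $z\in C([0,S];\cS^\infty)$ solve \eqref{eq:ext} with controls $(\theta,w,f)$. Suppose that $(\theta_j,w_j,f_j)\to(\theta,w,f)$ weakly-$*$ in $L^\infty(0,S;\R\times H^k_\sigma\times H^k)$ for every $k$. Then, for large $j$, the corresponding solution $z_j$ with $z_j(0)=z(0)$ exists on $[0,S]$, and $z_j\to z$ in $C([0,S];\cS^k)$ for every $k$.
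\item[(c)] There are $\lambda_0,C>0$ with the following property. If $|z(0)|_s+\|f\|_{L^\infty(0,S;H^s)}\leq\lambda\leq\lambda_0$, then \eqref{eq:euler} has a solution on $[0,S]$ with $|z(t)|_s\leq C\lambda$.
\end{enumerate}
\end{lmm}

\begin{proof}
Set $\widehat W(G):=W(G^{-1})$ on $\SL$. Whenever $\xi\cdot G\eta=0$, one has
\[
(F+\gamma\,\eta\otimes\xi)^{-1}=G-\gamma\,G\eta\otimes G^\top\xi .
\]
Hence $\widehat W$ also satisfies (H1).

A bound on $|z|_s$ confines $G$ to a compact subset of $\SL$. Extend $\widehat W$ smoothly and add $\kappa(\det G-1)^2$, which does not change it on $\SL$. For large $\kappa$, compactness gives $D^2\widehat W(G)[\eta\otimes\xi,\eta\otimes\xi]\geq c_0|\eta|^2|\xi|^2$ for \emph{all} $\eta,\xi$ and all $G$ near this compact set. G\r{a}rding's inequality follows:
\begin{equation}\label{eq:garding}
\int_\T D^2\widehat W(G)[\nabla b,\nabla b]\geq c_1\|\nabla b\|^2-C\|b\|^2 .
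\end{equation}
Its constants depend only on the compact set and on the Lipschitz norm of $G$.

Differentiating $W(e^{\gamma H}F)=\widehat W(Ge^{-\gamma H})$ for traceless $H$ shows that $\tau+G^\top D\widehat W(G)$ is a multiple of $I$. Since $G$ is a gradient, this gives
\[
P\dv\tau=-P\big[G^\top\dv D\widehat W(G)\big].
\]

\emph{Energy estimates.} For $|\beta|\leq k$ and $k\geq s$, put $u^\beta:=\partial^\beta u$ and $G^\beta:=\nabla\partial^\beta(a-x)$. Then
\begin{equation}\label{eq:diff}
\begin{aligned}
&\partial_tG^\beta+U\cdot\nabla G^\beta+\theta\,G\nabla u^\beta=R_1,\\
&\partial_tu^\beta+P\big[U\cdot\nabla u^\beta+\theta\,G^\top\dv\big(D^2\widehat W(G)G^\beta\big)\big]=PR_2 .
\end{aligned}
\end{equation}
Moser's inequalities give $\|R_1\|+\|R_2\|\leq C_k(1+|z|_k)$, where $C_k$ depends on $|z|_s$ and on bounds for $(\theta,w,f)$ in $\R\times H^{k+1}\times H^k$. Consider
\[
E_k:=\sum_{|\beta|\leq k}\int_\T\Big(|u^\beta|^2+D^2\widehat W(G)[G^\beta,G^\beta]\Big).
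\]
In $E_k'$, the two top-order terms carrying the factor $\theta$ cancel after one integration by parts. Thus $E_k'\leq C_k(1+|z|_k^2)$. By \eqref{eq:garding} and interpolation, $|z|_k^2\leq C(E_k+1)$.

The rate of change of the Lipschitz norm of $G$ is bounded in terms of $|z|_s$ and the controls. A continuity argument therefore bounds $|z|_s$ on an interval $[0,t_0]$, where $t_0$ depends only on bounds for $|z(0)|_s$ and the controls. On this interval every $|z|_k$ is bounded, provided that the data and controls have the corresponding regularity.

\emph{Existence.} Write the elastic force in terms of $\widehat W$, and add $\nu\Delta a$ and $\nu\Delta u$ to the right-hand sides of \eqref{eq:ext}. By \eqref{eq:garding}, the new terms contribute at most $C\nu(1+|z|_k^2)$ to $E_k'$. For a short time $G$ stays near the compact set, so the estimates are uniform as $\nu\to0$. The limit is a solution, and it satisfies $\det G=1$ because this quantity is transported.

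(a) For two solutions $(u,a)$ and $(u',a')$, let $v:=u-u'$ and $b:=a-a'$. The pair $(v,\nabla b)$ satisfies \eqref{eq:diff} with $|R_1|+|R_2|\leq C(|v|+|\nabla b|)$, and $|\partial_tb+U\cdot\nabla b|\leq C|v|$. By \eqref{eq:garding}, Gr\"onwall's lemma applies to $\int(|v|^2+D^2\widehat W(G)[\nabla b,\nabla b]+C|b|^2)$. Hence $v=0$ and $b=0$.

(b) Choose $t_0$ for the bound $1+\sup_t|z(t)|_s$. On $[0,t_0]$, the $z_j$ and their time derivatives are bounded in every Sobolev norm, so a subsequence converges uniformly in each of them. The system is affine in the controls. Hence the limit solves \eqref{eq:ext} with the controls $(\theta,w,f)$, and it equals $z$ by (a). Thus the whole sequence converges. Repeating this finitely many times covers $[0,S]$.

(c) For $\theta=1$, $w=0$ and small $|z|_s$, the energy $E_s$ is equivalent to $|z|_s^2$, by Plancherel's theorem. Also $\|R_1\|+\|R_2\|\leq C(|z|_s^2+\|f\|_s)$. Hence $E_s'\leq C(E_s^{3/2}+\|f\|_sE_s^{1/2})$, which gives the claim.
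\end{proof}

Given a solution of \eqref{eq:euler} on $[0,T]$, we call its force \emph{exterior} if $[0,T]$ is a finite union of closed intervals with the following property. For each of them there is a convex open subset $O$ of the cube such that, throughout the interval, $X(t,\Ob)\subseteq O$ and $f(t)$ is curl-free in $O$.

\begin{lmm}\label{lem:restrict}
Let $s>m+d/2+3$. Let $z\in L^\infty(0,T;\cS^s)$ solve \eqref{eq:euler} with an exterior force $f\in C([0,T];H^{s-1})$. Then the restriction of $X$ to $\Ob$ solves the first two equations of \eqref{eq:main}, with a pressure $p$ and the regularity stated in Theorem~\ref{thm:exact}. If $z$ and $f$ are smooth, so are $X$ and $p$.
\end{lmm}

\begin{proof}
The field $\partial_tu+u\cdot\nabla u-\dv\tau$ differs from $f$ by a curl-free field. In $O$ it therefore equals $-\nabla p_E$ for some $p_E$. By the Piola identity, \eqref{eq:main} holds with $p=p_E\circ X$, which we normalize to have zero mean over $\Omega$.

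The equations give $u\in C([0,T];H^{s-1})\cap C^1([0,T];H^{s-2})$ and $a-x\in C([0,T];H^s)$. The regularity now follows from
\[
\partial_t^2X=(\partial_tu+u\cdot\nabla u)\circ X,\qquad \nabla p=(\nabla X)^\top\big(\Dv DW(\nabla X)-\partial_t^2X\big).\qedhere
\]
\end{proof}

\section{Proofs of the main results}\label{sec:main}
We first state the two propositions on which the theorems rest. Their proofs occupy Sections~\ref{sec:approx} and~\ref{sec:local}.

\begin{prpstn}\label{prop:approx}
Let two admissible states and $\varepsilon>0$ be given. On every sufficiently large torus, the corresponding $z_0,z_1\in\cS^\infty$ have the following property. For each neighborhood $\mathcal N$ of $z_1$ in $\cS^\infty$, there is a smooth solution of \eqref{eq:euler} on $[0,\varepsilon]$ with $z(0)=z_0$ and $z(\varepsilon)\in\mathcal N$. Its force is smooth and exterior, and vanishes for $t$ near $0$ and $\varepsilon$.
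\end{prpstn}

For the local result we normalize the reference configuration. Translate $\Omega$ so that $\Ob\subseteq\overline{B_R}$, and fix $A\in\SL$. Replace $\Omega$, $W(F)$ and $X(t,y)$ by $A\Omega$, $W(FA)$ and $X(t,A^{-1}y)$. This preserves \eqref{eq:main}, (H1) and (H2). It also preserves admissibility, because on a bounded set every affine map of determinant one agrees with the time-one map of a compactly supported, time-dependent, divergence-free field.

Let $c$ be the value of $c(A)$ for the original energy. In the new variables, put $\cE_r:=\{x:|A^{-1}x|<r\}$ and $\cA_0:=D^2W(I)$. Then $\Ob\subseteq\overline{\cE_R}$. The definition of $c(A)$ and Plancherel's theorem give
\begin{equation}\label{eq:speed}
\int_\T\cA_0\nabla\zeta:\nabla\zeta\geq c^2\|\nabla\zeta\,A\|^2\qquad\text{for all }\zeta\in H^1_\sigma .
\end{equation}

\begin{prpstn}\label{prop:local}
In these variables, let $r>R$ and $T_1>2r/c$, and suppose that the cube contains $\overline{\cE_r}$. There is $\delta_*>0$ such that any $z_0,z_1\in\cS^s$ with $|z_0|_s,|z_1|_s\leq\delta_*$ are joined by a solution $z\in L^\infty(0,T_1;\cS^s)$ of \eqref{eq:euler}. Its force belongs to $C([0,T_1];H^{s-1})$, is exterior, and vanishes for $t$ near $0$ and $T_1$.
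\end{prpstn}

\begin{proof}[Proof of Theorems~\ref{thm:exact} and~\ref{thm:approx}]
Theorem~\ref{thm:approx} follows from Proposition~\ref{prop:approx} with $\varepsilon=T$ and from Lemma~\ref{lem:restrict}.

For Theorem~\ref{thm:exact}, take $s>m+d/2+3$. Since $T>T_*$, we can choose $A$, $r>R$ and $T_1$ with $2r/c(A)<T_1<T$. Normalize as above and put $\varepsilon:=(T-T_1)/2$.

Fix a torus which contains $\overline{\cE_r}$ and is large enough for Proposition~\ref{prop:approx} to apply to two pairs of states. These are $(X_0,V_0)$ and $(X_1,-V_1)$, each with the rest state $(\mathrm{id},0)$ as target. Let $\delta_*$ be the constant of Proposition~\ref{prop:local} on this torus.

Proposition~\ref{prop:approx} drives $z_0$ in time $\varepsilon$ to a state $z_0'$ with $|z_0'|_s\leq\delta_*$. The system \eqref{eq:euler} is invariant under $(u,a,f)(t)\mapsto(-u,a,f)(\varepsilon-t)$. Hence the second application yields a state $z_1'$ with $|z_1'|_s\leq\delta_*$ which is driven to $z_1$ in time $\varepsilon$. Proposition~\ref{prop:local} joins $z_0'$ to $z_1'$ in time $T_1$.

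The three forces vanish near the junctions, so their concatenation is continuous in time. Lemma~\ref{lem:restrict} completes the proof.
\end{proof}

\section{Proof of the approximate controllability result}\label{sec:approx}
We first reach a neighborhood of $z_1$ with the enlarged system, using controls with $\int\theta\,dt=\varepsilon$. The drift is then replaced by potential flows, and $\int\theta\,dt$ becomes the physical time.

\subsection{Choice of the shears and of the torus}
Let $\Phi_i,u_i$, $i=0,1$, represent the two admissible states, and fix $\rho_0$ with $\Ob\subseteq B_{\rho_0}$. The fields
\[
\alpha_i:=(\nabla\Phi_i)^\top(u_i\circ\Phi_i)\in C_c^\infty(\R^d;\R^d)
\]
satisfy $(\Phi_i)_\sharp\alpha_i=u_i$.

Expand $\alpha_0-\alpha_1$ in a Fourier series on a fixed cube containing its support and $B_{\rho_0}$. The constant term and the longitudinal parts are curl-free. Thus, modulo curl-free fields in $B_{\rho_0}$,
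\begin{equation}\label{eq:fourier}
\alpha_0-\alpha_1\equiv\sum_{j\geq1}b_j\cos(k_j\,\xi_j\cdot y+\vartheta_j).
\end{equation}
Here $|\xi_j|=1$, $k_j>0$, $0\neq b_j\perp\xi_j$, and $\sum_j|b_j|(1+k_j)^n<\infty$ for every $n$. Let $r_J$ be the sum of the terms with $j>J$. It tends to zero with all its derivatives, uniformly on $\R^d$. Put
\[
N:=\varepsilon^{-1}\Big(1+\sum_j|b_j|\Big),\qquad t_j:=|b_j|/N,
\]
so that $\sum_jt_j<\varepsilon$.

For a unit vector $\xi$, consider $W_\xi(\gamma):=W(I+\gamma\otimes\xi)$ on $\xi^\perp$. By (H1) its Hessian is positive definite, and by (H2) it is superlinear. Hence $\nabla W_\xi$ is a diffeomorphism of $\xi^\perp$ onto itself. Convexity gives $W_\xi(\gamma)\leq W(I)+|\nabla W_\xi(\gamma)||\gamma|$. By (H2), a bound on $|\nabla W_\xi(\gamma)|$ therefore implies a bound on $|\gamma|$, uniformly in $\xi$.

Define smooth functions $\gamma_j,\beta_j\colon\R\to\xi_j^\perp$ by
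\begin{equation}\label{eq:shear}
\nabla W_{\xi_j}(\gamma_j(\sigma))=-N\frac{b_j}{|b_j|}\int_0^\sigma\cos(k_j\sigma'+\vartheta_j)\,d\sigma',\qquad\beta_j(\sigma):=\int_0^\sigma\gamma_j(\sigma')\,d\sigma'.
\end{equation}
For $|\sigma|\leq\rho_0$, the right-hand side of the first equation is bounded by $N\rho_0$. Hence $\beta_j(\sigma)$ is bounded there, \emph{uniformly in $j$}. The field $\beta_j(\xi_j\cdot x)$ is divergence-free, and its flow is $y\mapsto y+t\beta_j(\xi_j\cdot y)$.

We can thus fix $\rho$ such that $B_\rho$ contains the trajectories of $\overline{B_{\rho_0}}$ under all these flows for $0\leq t\leq1$. We also require $B_\rho$ to contain the supports of $u_0,u_1$ and of the fields generating $\Phi_0,\Phi_1$. From now on, $\T$ is any fixed torus with $L>10\rho$.

Take $\chi_\rho\in C_c^\infty(B_{5\rho})$ equal to $1$ on $B_{4\rho}$. By Poincar\'e's lemma, every smooth divergence-free field $v$ on $\R^d$ can be written as $v=\dv\psi$ with $\psi$ smooth and skew-symmetric. Then
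\[
[v]:=\dv(\chi_\rho\psi)\in C^\infty_\sigma
\]
agrees with $v$ on $B_{4\rho}$. Let $S_j$ be the time-one map of $[\beta_j(\xi_j\cdot x)]$. On $B_{\rho_0}$ one has $S_j(y)=y+\beta_j(\xi_j\cdot y)$.

\subsection{A trajectory of the enlarged system}
Fix $J$ and concatenate the following five phases.
\begin{enumerate}
\item Drift backwards along the isotopy that defines $\Phi_0$. By \eqref{eq:drift}, the state becomes $(P\alpha_0,\mathrm{id})$.

\item For $j=1,\dots,J$, drift to the configuration $S_j$, hold for the time $t_j$, and drift back to the identity. By \eqref{eq:drift} and \eqref{eq:hold}, this adds to $u$ the field
\[
t_j\,P\big[(\nabla S_j)^\top\Dv DW(\nabla S_j)\big].
\]
On $B_{\rho_0}$ one has $\Dv DW(\nabla S_j)=\mathbf t'(\xi_j\cdot y)$, where $\mathbf t:=DW(I+\gamma_j\otimes\xi_j)\xi_j$. Moreover, $(\nabla S_j)^\top\mathbf t'=\mathbf t'+(\gamma_j\cdot\mathbf t')\xi_j$. Any scalar function of $\xi_j\cdot y$ times $\xi_j$ is a gradient, and the projection of $\mathbf t$ onto $\xi_j^\perp$ is $\nabla W_{\xi_j}(\gamma_j)$. By \eqref{eq:shear}, the added field therefore equals
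\[
-b_j\cos(k_j\,\xi_j\cdot y+\vartheta_j)
\]
modulo curl-free fields in $B_{\rho_0}$.

\item Hold the identity configuration for the time $\varepsilon-\sum_{j\leq J}t_j$. This does not change the state. By \eqref{eq:fourier}, the present velocity $\tilde u$ equals $\alpha_1+r_J$ modulo curl-free fields in $B_{\rho_0}$.

\item For one unit of time, take $\theta=0$, $w=0$ and
\[
f:=P(\alpha_1+\chi_\rho r_J)-\tilde u .
\]
This force is curl-free in $B_{\rho_0}$. The state becomes $(P(\alpha_1+\chi_\rho r_J),\mathrm{id})$.

\item Drift along the isotopy that defines $\Phi_1$. The final state is
\[
\big(u_1+P(\Phi_1)_\sharp(\chi_\rho r_J),\ \Phi_1^{-1}\big).
\]
\end{enumerate}
We may assume that $\mathcal N$ is open. Fix $J$ so large that the final state lies in $\mathcal N$. The controls are piecewise smooth, $\int\theta\,dt=\varepsilon$, and $f=0$ outside phase (4). Furthermore,
\begin{equation}\label{eq:constraints}
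X(t,\Ob)\subseteq B_\rho\ \text{ at all times},\qquad X(t,\Ob)\subseteq B_{\rho_0}\ \text{ during phase (4)}.
\end{equation}

\subsection{Replacement of the drift by potential flows}
Let $\cW$ be the space of all fields in $C^\infty_\sigma$ which are curl-free in $B_{2\rho}$.

Let $M$ be a symmetric traceless matrix with operator norm less than $\log2$. Then $[Mx]\in\cW$. The flow $\Psi_t$ of $[Mx]$ equals $e^{tM}$ on $B_{2\rho}$ for $|t|\leq1$. In particular, $\Psi_t(B_\rho)\subseteq B_{2\rho}$ for these $t$. With $\Psi:=\Psi_1$, we call each field
\[
\Psi^*v:=(\nabla\Psi)^{-1}(v\circ\Psi),\qquad v\in\cW,
\]
a \emph{generator}. Scalar multiples of generators are generators. Taking $M=0$ and $[0]=0$ shows that the elements of $\cW$ are generators.

\begin{lmm}\label{lem:dense}
The span of the generators is dense in $C^\infty_\sigma$.
\end{lmm}

We postpone the proof and modify the above controls in several steps. Each step preserves $\int\theta\,dt=\varepsilon$. Steps~\ref{st:1} to~\ref{st:3} leave the controls of phase (4) unchanged.

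\begin{step}\label{st:1}
By Lemma~\ref{lem:dense}, the drift is a limit of piecewise constant drifts with values in the span of the generators. The approximants can be taken bounded in $L^\infty_tH^k$ and convergent in $L^1_tH^k$ for every $k$. The conditions \eqref{eq:constraints} and the requirement that the final state lie in $\mathcal N$ are open. By Lemma~\ref{lem:cauchy}\,(b), they hold for a sufficiently good approximant, which we fix.
\end{step}

\begin{step}\label{st:2}
Consider an interval on which the control is a constant $(\theta,v_1+\dots+v_n,0)$, with generators $v_i$. Replace it by a control which switches periodically, spending equal times at the values
\[
((n+1)\theta,0,0),\quad(0,(n+1)v_1,0),\quad\dots,\quad(0,(n+1)v_n,0).
\]
As the number of periods tends to infinity, these controls converge weakly-$*$ to the previous one. By Lemma~\ref{lem:cauchy}\,(b), the open conditions persist for a large number of periods, which we fix.
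\end{step}

\begin{step}\label{st:3}
The drift is now nonzero only on intervals with control $(0,\Psi^*v,0)$, where $v\in\cW$. Replace each such interval, of length $\ell$, by three intervals with $\theta=0$ and $f=0$. On these, use the drift $[Mx]$ for time $1$, then $v$ for time $\ell$, and then $-[Mx]$ for time $1$.

Since $\exp(t\Psi^*v)=\Psi^{-1}\circ\exp(tv)\circ\Psi$ and \eqref{eq:drift} is a group action, the state at the end of the replacement is unchanged. During the replacement the body stays in $\bigcup_{0\leq t\leq1}\Psi_t(B_\rho)\subseteq B_{2\rho}$. Thus the drift now takes values in $\cW$, and \eqref{eq:constraints} holds with $B_{2\rho}$ in place of $B_\rho$.
\end{step}

\begin{step}\label{st:4}
Multiply $w$ and $f$ by a smooth cutoff in time which vanishes near the switching times and the endpoints. Replace $\theta$ by a smooth, strictly positive function with integral $\varepsilon$. This can be done with uniformly bounded approximants that converge in $L^1$ in time. By Lemma~\ref{lem:cauchy}\,(b), the final state remains in $\mathcal N$, and the constraints obtained in Step~\ref{st:3} persist.
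\end{step}

\begin{step}
Introduce the physical time $t':=\int_0^t\theta\in[0,\varepsilon]$, and put $\tilde w:=w/\theta$ and $v:=u+\tilde w$. By \eqref{eq:ext}, the pair $(v,a)$ solves \eqref{eq:euler} in the time $t'$, with the force
\[
\tilde f:=f/\theta+\partial_{t'}\tilde w+v\cdot\nabla\tilde w-(\nabla\tilde w)^\top u .
\]
Near both endpoints, $v=u$ and $\tilde f=0$.

In phase (4), the force $\tilde f=f/\theta$ is curl-free in $B_{\rho_0}$. At all other times $f=0$, and $\nabla\tilde w$ is symmetric in $B_{2\rho}$. There one has
\[
\tilde f=\partial_{t'}\tilde w+\tfrac12\nabla|\tilde w|^2,
\]
which is curl-free. Hence $\tilde f$ is exterior, and Proposition~\ref{prop:approx} follows. \qed
\end{step}

\begin{proof}[Proof of Lemma~\ref{lem:dense}]
By Fourier expansion, it suffices to approximate a periodic field $\cos(kx_1+\vartheta)e_2$. Here $k>0$, the vectors $e_1,e_2$ are orthonormal, and $x_i:=e_i\cdot x$. For $\mu\in\R$, put
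\[
\psi_\mu:=-k^{-1}\sin(kx_1+\vartheta)\cosh(k\mu x_2)\,(e_1\otimes e_2-e_2\otimes e_1).
\]
Then
\[
\dv\psi_\mu=-\mu\sin(kx_1+\vartheta)\sinh(k\mu x_2)\,e_1+\cos(kx_1+\vartheta)\cosh(k\mu x_2)\,e_2 .
\]
The given field is $\dv\psi_0$, and $\dv((1-\chi_\rho)\psi_0)$ belongs to $\cW$. It remains to approximate $v_0$, where $v_\mu:=\dv(\chi_\rho\psi_\mu)$.

For $1/4<\mu<4$, take $M:=\frac12(\log\mu)(e_2\otimes e_2-e_1\otimes e_1)$. On $B_{2\rho}$, the push-forward of $v_\mu$ under the corresponding $\Psi$ equals
\[
e^M(\dv\psi_\mu)(e^{-M}x)=\nabla\big(k^{-1}\cos(k\sqrt\mu\,x_1+\vartheta)\sinh(k\sqrt\mu\,x_2)\big).
\]
This push-forward is divergence-free and compactly supported in the cube, so it belongs to $\cW$. Hence $v_\mu$ is a generator for $1/4<\mu<4$.

Let $\ell$ be a continuous linear functional on $C^\infty_\sigma$ which annihilates all generators. The function $\mu\mapsto\ell(v_\mu)$ is real-analytic on $\R$ and vanishes on $(1/4,4)$. Thus $\ell(v_0)=0$, and the Hahn--Banach theorem gives the claim.
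\end{proof}

\section{Proof of the local exact controllability result}\label{sec:local}
Fix radii $R<r_1<r_2<r_3<r$. Let $\chi\in C^\infty(\T;[0,1])$ vanish on $\cE_{r_1}$ and equal $1$ outside $\cE_{r_2}$. Fix a compact interval $J\subseteq(0,T_1)$ with $|J|>2r/c$, and a function $\eta\in C_c^\infty((0,T_1);[0,1])$ equal to $1$ on $J$.

We look for a force $f=\chi g$ with $g$ in the set
\[
\cU_\lambda:=\big\{g:\ g(t)=0\text{ for }t\notin\operatorname{supp}\eta,\quad\|g\|_{L^\infty H^s}+\|\partial_tg\|_{L^\infty H^{s-1}}\leq\lambda\big\}.
\]
This set is convex and compact in $C([0,T_1];H^{s-1})$.

\subsection{A reformulation with linear constraints}
Let $z$ solve \eqref{eq:euler} with $f=\chi g$, and put $D_t:=\partial_t+u\cdot\nabla$. Define the symmetric tensor $\cA(F)$ by
\[
\cA(F)H:H':=D^2W(F)[HF,H'F],
\]
so that $\cA(I)=\cA_0$. From $D_tF=(\nabla u)F$ we get $D_t\tau=\cA(F)\nabla u+\tau(\nabla u)^\top$. Since $\dv u=0$,
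\[
(D_t\dv\tau)_i=(\dv\cA(F)\nabla u)_i+\partial_k\tau_{il}\,\partial_lu_k-\partial_ku_l\,\partial_l\tau_{ik}=(\dv\cA(F)\nabla u)_i .
\]
Write $\dv\tau=n+\nabla\pi$ with $n:=P\dv\tau$. Note that $P[u\cdot\nabla\nabla\pi]=-P[(\nabla u)^\top\nabla\pi]$. Hence $(u,n)$ solves
\begin{equation}\label{eq:lin}
\begin{cases}
\partial_tu+P[\bar u\cdot\nabla u]=n+P[\chi g],\\
\partial_tn+P[\bar u\cdot\nabla n]=P\dv(\cA\nabla u)+h,
\end{cases}
\end{equation}
with
\begin{equation}\label{eq:coeff}
\bar u=u,\qquad\cA=\cA(F),\qquad h=P\big[(\nabla u)^\top(I-P)\dv\tau\big].
\end{equation}

We now regard \eqref{eq:lin} as a linear system in $Z:=H^s_\sigma\times H^{s-1}_\sigma$. Its coefficients are a field $\bar u$ with values in $H^s_\sigma$ and a symmetric tensor $\cA$. They are assumed to satisfy
\begin{equation}\label{eq:small}
\|\bar u\|_{L^\infty H^s}+\|\cA-\cA_0\|_{L^\infty H^s}+\|\partial_t\cA\|_{L^\infty((0,T_1)\times\T)}\leq\delta .
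\end{equation}

\begin{lmm}\label{lem:linear}
There are $\delta_0,C_0>0$ such that the following holds whenever \eqref{eq:small} is true with $\delta\leq\delta_0$. Let $\omega_0,\omega_1\in Z$ and $h\in L^\infty(0,T_1;H^{s-1}_\sigma)$, and put
\[
\lambda:=C_0\big(\|\omega_0\|_Z+\|\omega_1\|_Z+\|h\|_{L^\infty H^{s-1}}\big).
\]
Then there are $g\in\cU_\lambda$ and a solution $(u,n)$ of \eqref{eq:lin} going from $\omega_0$ to $\omega_1$, with $\|(u,n)\|_{L^\infty Z}\leq\lambda$. Moreover, solutions of \eqref{eq:lin} in $L^\infty Z$ are determined by $g$, $h$ and their initial value.
\end{lmm}

We first deduce Proposition~\ref{prop:local} from this lemma.

\subsection{Existence of a fixed point}
Let $\lambda>0$ be small, put $\delta_*:=\lambda^2$, and let $|z_0|_s,|z_1|_s\leq\delta_*$. The pairs $\omega_i=(u_i,n_i)$ associated with $z_i$ satisfy $\|\omega_i\|_Z\leq C\lambda^2$.

For $g\in\cU_\lambda$, let $z^g$ be the solution of \eqref{eq:euler} with initial state $z_0$ and force $\chi g$. By Lemma~\ref{lem:cauchy}\,(c), it exists on $[0,T_1]$ and $|z^g|_s\leq C\lambda$. Its coefficients \eqref{eq:coeff} therefore satisfy \eqref{eq:small} with $\delta=C\lambda$, and $\|h\|_{L^\infty H^{s-1}}\leq C\lambda^2$.

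Let $\Gamma(g)$ be the set of all $g'\in\cU_\lambda$ with the following property. The system \eqref{eq:lin}, with the coefficients and source computed from $z^g$ and with control $g'$, has a solution from $\omega_0$ to $\omega_1$ whose norm in $L^\infty Z$ is at most $1$. This set is convex. By Lemma~\ref{lem:linear}, it is nonempty once $\lambda$ is so small that $C\lambda\leq\delta_0$ and $CC_0\lambda^2\leq\lambda\leq1$.

The graph of $\Gamma$ is closed. Indeed, let $g_j\to g$ and $g_j'\to g'$ with $g_j'\in\Gamma(g_j)$. By the Arzel\`a--Ascoli theorem and Lemma~\ref{lem:cauchy}\,(a), $z^{g_j}\to z^g$ in $C([0,T_1];\cS^{s-1})$. A subsequence of the associated solutions of \eqref{eq:lin} converges in $C([0,T_1];H^{s-1}\times H^{s-2})$. We can pass to the limit in the equations, the endpoint conditions and the bound. Thus $g'\in\Gamma(g)$.

The Kakutani--Fan theorem \cite{Fan} states that a correspondence from a nonempty compact convex subset of a locally convex space into itself has a fixed point, provided that its graph is closed and its values are nonempty and convex. Take $g\in\Gamma(g)$. The pair $(u,n)$ associated with $z^g$ solves the same linear problem as the solution in the definition of $\Gamma(g)$. By uniqueness, $(u,n)(T_1)=\omega_1$.

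It remains to show that $b:=a(T_1)-a_1$ vanishes. Both maps have determinant one and gradients within $C\lambda$ of $I$. Hence $|\dv b|\leq C\lambda|\nabla b|$, and $\zeta:=Pb$ satisfies $\|\nabla(b-\zeta)\|\leq C\lambda\|\nabla b\|$. The two stresses obey
\[
\tau(T_1)-\tau_1=-\cA_0\nabla b-DW(I)(\nabla b)^\top+O(\lambda|\nabla b|).
\]
Since $n(T_1)=n_1$, the left-hand side is orthogonal to $\nabla\zeta$ in $L^2$. Also, $\int DW(I)(\nabla\zeta)^\top:\nabla\zeta=0$ because $\dv\zeta=0$. Therefore
\[
\int_\T\cA_0\nabla\zeta:\nabla\zeta\leq C\lambda\|\nabla b\|^2 .
\]
For small $\lambda$, \eqref{eq:speed} now forces $\nabla b=0$. As $b$ has zero mean, $z^g(T_1)=z_1$.

Finally, for small $\lambda$ the body stays in $\cE_{r_1}$, where $\chi g=0$. The force is thus exterior, and Proposition~\ref{prop:local} is proved. \qed

\subsection{An observability inequality}
The proof of Lemma~\ref{lem:linear} uses the homogeneous system
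\begin{equation}\label{eq:adj}
\partial_t\psi+P[\bar u\cdot\nabla\psi]=\varphi,\qquad\partial_t\varphi+P[\bar u\cdot\nabla\varphi]=P\dv(\cA\nabla\psi).
\end{equation}

\begin{lmm}\label{lem:obs}
There are $\delta_0,C>0$ such that, for all smooth coefficients satisfying \eqref{eq:small} with $\delta\leq\delta_0$, every smooth solution of \eqref{eq:adj} with values in $C^\infty_\sigma\times C^\infty_\sigma$ obeys
\begin{equation}\label{eq:obs}
\sup_{[0,T_1]}\big(\|\psi\|_{1-s}^2+\|\varphi\|_{-s}^2\big)\leq C\int_J\|\chi\varphi\|_{-s}^2\,dt .
\end{equation}
\end{lmm}

\begin{proof}
\emph{Reduction to the energy space.} Let $\Lambda:=(1-\Delta)^{1/2}$. The Kato--Ponce inequality \cite{KP} gives $\|[\Lambda^s,b]v\|\leq C\|b\|_s\|v\|_{s-1}$. Since $[\Lambda^{-s},b]=-\Lambda^{-s}[\Lambda^s,b]\Lambda^{-s}$, duality yields
\begin{equation}\label{eq:KP}
\|[\Lambda^{-s},b]v\|_1\leq C\|b\|_s\|v\|_{-s}.
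\end{equation}
Put $\zeta:=\Lambda^{-s}\psi$, $v:=\Lambda^{-s}\varphi$, $D_t:=\partial_t+\bar u\cdot\nabla$ and
\[
E:=\frac12\int_\T\big(|v|^2+\cA\nabla\zeta:\nabla\zeta\big).
\]
For small $\delta$, \eqref{eq:speed} shows that $E$ is equivalent to $\|\zeta\|_1^2+\|v\|^2$. We claim that
\begin{equation}\label{eq:conj}
D_t\zeta=v+e_1,\qquad D_tv=\dv(\cA\nabla\zeta)-\nabla q+e_2,
\end{equation}
where
\[
\|e_1\|_1+\|e_2\|\leq C\delta E^{1/2},\qquad\|q\|\leq CE^{1/2}.
\]
Indeed, take $q:=\Delta^{-1}\dv\dv(\cA\nabla\zeta)$. The commutators with $\Lambda^{-s}$ are bounded by \eqref{eq:KP}, after writing $\bar u\cdot\nabla\varphi=\dv(\varphi\otimes\bar u)$. The terms $(I-P)[\bar u\cdot\nabla\zeta]$ and $(I-P)[\bar u\cdot\nabla v]$ are bounded by means of the identity $\dv(\bar u\cdot\nabla v)=\dv(v\cdot\nabla\bar u)$, which holds for every divergence-free $v$.

From \eqref{eq:conj} one obtains
\begin{equation}\label{eq:energy}
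|E'|\leq C\delta E .
\end{equation}

\emph{Two multiplier estimates.} Let $\mathbf m(x):=\chi_1(x)x$, where $\chi_1\in C_c^\infty(\cE_r;[0,1])$ equals $1$ on $\cE_{r_3}$. Then $|A^{-1}\mathbf m|\leq r$, and $\nabla\mathbf m=I$ outside the set $\Sigma:=\T\setminus\cE_{r_3}$. Put
\[
Q:=\int_\T v\cdot\Big(\mathbf m\cdot\nabla\zeta+\frac{d-1}{2}\zeta\Big).
\]
Up to errors bounded by $C\delta E$, \eqref{eq:conj} and integration by parts give
\begin{align*}
Q'={}&\frac12\int(\dv\mathbf m)\big(\cA\nabla\zeta:\nabla\zeta-|v|^2\big)-\int\cA\nabla\zeta:(\nabla\zeta\,\nabla\mathbf m)\\
&+\int q\operatorname{tr}(\nabla\zeta\,\nabla\mathbf m)+\frac{d-1}{2}\int\big(|v|^2-\cA\nabla\zeta:\nabla\zeta\big).
\end{align*}
If $\nabla\mathbf m$ is replaced by $I$, the right-hand side equals $-E$, because $\dv\zeta=0$. Hence
\begin{equation}\label{eq:mult1}
|Q'+E|\leq C\delta E+CE^{1/2}\big(\|v\|_{L^2(\Sigma)}+\|\nabla\zeta\|_{L^2(\Sigma)}\big).
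\end{equation}
Furthermore, \eqref{eq:speed} implies
\begin{equation}\label{eq:Q}
\|v\|\,\|\mathbf m\cdot\nabla\zeta\|\leq r\|v\|\,\|\nabla\zeta\,A\|\leq\frac rc(1+C\delta)E .
\end{equation}

Next, differentiate $\int\chi^2v\cdot\zeta$. The pressure contributes $\int q\,\nabla(\chi^2)\cdot\zeta$, so
\[
\frac{d}{dt}\int\chi^2v\cdot\zeta=\|\chi v\|^2-\int\cA_0\nabla(\chi\zeta):\nabla(\chi\zeta)+O\big(\delta E+E^{1/2}\|\zeta\|\big).
\]
Since $\dv(\chi\zeta)=\nabla\chi\cdot\zeta$, we have $\|\nabla(I-P)(\chi\zeta)\|\leq C\|\zeta\|$. Applying \eqref{eq:speed} to $P(\chi\zeta)$ and integrating over $J$ gives
\begin{equation}\label{eq:mult2}
\int_J\|\chi\nabla\zeta\|^2\,dt\leq C\int_J\|\chi v\|^2\,dt+C\sup_J\big(\delta E+E^{1/2}\|\zeta\|\big).
\end{equation}

\emph{Compactness and uniqueness.} Suppose that the lemma is false. Then there are coefficients with $\delta_j\to0$ and solutions with
\[
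E_j(0)=1,\qquad\int_J\|\chi\varphi_j\|_{-s}^2\,dt\to0 .
\]
By \eqref{eq:energy}, $E_j\to1$ uniformly. By \eqref{eq:conj} and the Arzel\`a--Ascoli theorem, a subsequence of $(\zeta_j,v_j)$ converges in $C([0,T_1];L^2\times H^{-1})$. The limits $\psi$ and $\varphi$ of $\psi_j$ and $\varphi_j$ solve \eqref{eq:adj} with $\bar u=0$ and $\cA=\cA_0$. For $t\in J$, $\varphi(t)$ is supported in $\overline{\cE_{r_2}}$.

Let $\tilde\zeta$ be a mollification of $\varphi$ in space, supported in $\cE_{r_3}$ for $t\in J$. The pair $(\tilde\zeta,\partial_t\tilde\zeta)$ satisfies \eqref{eq:conj} with $\delta=0$ and vanishes on $\Sigma$. Its energy $\tilde E$ is constant, and \eqref{eq:mult1} becomes $\tilde Q'=-\tilde E$ on $J$. As in \cite{Kom}, an integration by parts gives
\[
\Big\|x\cdot\nabla\tilde\zeta+\frac{d-1}{2}\tilde\zeta\Big\|^2=\|x\cdot\nabla\tilde\zeta\|^2-\frac{d^2-1}{4}\|\tilde\zeta\|^2\leq\|x\cdot\nabla\tilde\zeta\|^2 .
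\]
By \eqref{eq:Q}, $|\tilde Q|\leq(r/c)\tilde E$. Therefore $|J|\tilde E\leq(2r/c)\tilde E$, and $\tilde E=0$ by the choice of $J$. It follows that $\varphi=0$ on $J$. Then $P\dv(\cA_0\nabla\psi)=0$, and so $\psi=0$ on $J$.

We have shown that $\|\zeta_j\|+\|v_j\|_{-1}\to0$ uniformly on $J$. Since $\chi v_j=\Lambda^{-s}(\chi\varphi_j)-[\Lambda^{-s},\chi]\Lambda^sv_j$ and $\chi$ is smooth,
\[
\|\chi v_j\|\leq\|\chi\varphi_j\|_{-s}+C\|v_j\|_{-1}.
\]
Thus $\chi v_j\to0$ in $L^2(J\times\T)$. By \eqref{eq:mult2}, the same holds for $\chi\nabla\zeta_j$. Recall that $\chi=1$ on $\Sigma$. Integrating \eqref{eq:mult1} over $J$ and using \eqref{eq:Q}, we find $|J|\leq2r/c$ in the limit. This contradicts the choice of $J$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:linear}}
The difference of two solutions of \eqref{eq:lin} solves \eqref{eq:adj}. It satisfies \eqref{eq:conj} directly, without conjugation by $\Lambda^{-s}$. Uniqueness therefore follows from \eqref{eq:energy}.

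For existence, assume first that the coefficients are smooth. The energy estimate for \eqref{eq:adj} then holds at every Sobolev level. Galerkin approximation solves the system forwards and backwards in each space $H^{k+1}_\sigma\times H^k_\sigma$. By density, \eqref{eq:obs} extends to all final data $Y=(\psi,\varphi)(T_1)$ in $Z':=H^{1-s}_\sigma\times H^{-s}_\sigma$. By \eqref{eq:energy}, the flow on $Z'$ is bounded independently of the coefficients.

Solutions of \eqref{eq:lin} and \eqref{eq:adj} are related by
\begin{equation}\label{eq:dual}
\frac{d}{dt}\big(\langle u,\varphi\rangle-\langle n,\psi\rangle\big)=\langle\chi g,\varphi\rangle-\langle h,\psi\rangle .
\end{equation}
By Lemma~\ref{lem:obs}, the bounded bilinear form $\int_0^{T_1}\eta\,(\chi\varphi,\chi\varphi')_{H^{-s}}\,dt$ is uniformly coercive on $Z'$. Write $\omega_i=(u_i,n_i)$. The Lax--Milgram lemma gives $Y\in Z'$ such that, for all $Y'\in Z'$,
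\begin{align*}
\int_0^{T_1}\eta\,(\chi\varphi,\chi\varphi')_{H^{-s}}\,dt={}&\langle u_1,\varphi'(T_1)\rangle-\langle n_1,\psi'(T_1)\rangle\\
&-\langle u_0,\varphi'(0)\rangle+\langle n_0,\psi'(0)\rangle+\int_0^{T_1}\langle h,\psi'\rangle\,dt .
\end{align*}
Moreover, $\|Y\|_{Z'}\leq C(\|\omega_0\|_Z+\|\omega_1\|_Z+\|h\|_{L^\infty H^{s-1}})$.

Take $g:=\eta\,\Lambda^{-2s}(\chi\varphi)$. By \eqref{eq:dual}, the solution of \eqref{eq:lin} starting from $\omega_0$ ends at $\omega_1$. Multiplication by a function in $H^s$ is bounded on $H^{-s}$, so \eqref{eq:adj} gives $\|\partial_t\varphi\|_{-s-1}\leq C\|Y\|_{Z'}$. Hence
\[
\|g\|_{L^\infty H^s}+\|\partial_tg\|_{L^\infty H^{s-1}}\leq C\|Y\|_{Z'} .
\]
Integrating \eqref{eq:dual} over $[0,t]$, with arbitrary data in $Z'$ at time $t$, gives the bound for $(u,n)$ in $L^\infty Z$. All constants are independent of the coefficients.

For general coefficients, extend them in time by reflection and mollify them in time and space. This preserves \eqref{eq:small}. The resulting controls are compact in $C([0,T_1];H^{s-1})$, and the resulting solutions are compact in $C([0,T_1];H^{s-1}\times H^{s-2})$. Any limit point has the required properties. \qed

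\end{document}
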